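\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\pdet}{\operatorname{det}'}
\newcommand{\FK}{\operatorname{det}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Determinant approximation fails for free groups and large groups}
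\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An element of the integral group ring of a residually finite group has a determinant in each finite quotient. L\"uck's approximation conjecture predicts that, along a residual chain, these determinants grow at the rate given by the Fuglede--Kadison determinant. It is known to hold for the infinite cyclic group and to fail for the Heisenberg group.

We disprove it for non-abelian free groups, and more generally for every finitely generated residually finite large group. This includes hyperbolic surface groups and the fundamental groups of hyperbolic $3$-manifolds of finite volume. The element is $1+x+y$, where $x$ and $y$ generate a free group. The chain is cofinal among all subgroups of finite index, and the determinants grow subexponentially.

We deduce that, for each $d\geq3$, there is a tower of $d$-regular Cayley graphs with girth tending to infinity in which the product of the nonzero adjacency eigenvalues is subexponential. We also give an application to torsion in homology and to higher dimensional spanning trees.
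\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the growth of determinants in towers of finite regular covers. Its purpose is to settle, in the negative, the \emph{approximation conjecture for Fuglede--Kadison determinants} for free groups and for the groups which virtually map onto them.

Let us recall the conjecture. Let $G$ be a group and let $f\in\Z G$. Left multiplication by $f$ is a bounded operator on $\ell^2(G)$. If $\mu_f$ denotes the spectral measure of $(f^*f)^{1/2}$ at the identity element, the \emph{Fuglede--Kadison determinant} of $f$ is
\[ \FK_G(f):=\exp\int_{(0,\infty)}\log t\,d\mu_f(t). \]
For a normal subgroup $N$ of finite index, let $f_N$ be the operator induced on $\C[G/N]$, and let $\pdet(f_N)$ be the product of its nonzero singular values. A \emph{residual chain} is a sequence $N_1\supseteq N_2\supseteq\cdots$ of normal subgroups of finite index with trivial intersection. The group $G$ satisfies the approximation conjecture if
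\begin{equation}\label{eq:conj}
\lim_{i\to\infty}\pdet(f_{N_i})^{1/[G:N_i]}=\FK_G(f)
\end{equation}
for every residual chain and every $f$, and more generally for every matrix over $\Q G$. See \cite[Question 13.52]{Luc02} and the survey \cite{Luc16}.

\medskip

Before stating our results, we describe what is known and why the question matters.

First, the upper limit in \eqref{eq:conj} never exceeds the right-hand side \cite{Luc94,Luc16}. Equality holds for $G=\Z$, where it rests on diophantine approximation and fails for complex coefficients \cite{Sch95}, \cite[Chapter 13]{Luc02}. It also holds for the Laplacian of a Cayley graph. In that case the determinants count spanning trees, and convergence follows from theorems of McKay \cite{McK83} for regular graphs of large girth and of Lyons \cite{Lyo05} in general.

\medskip

Second, determinants of higher boundary operators count higher dimensional spanning trees, weighted by their torsion \cite{Kal83,DKM09,Lyo09}. They are the link between $L^2$-torsion and the growth of torsion in homology. For this reason the conjecture is of particular interest for fundamental groups of hyperbolic $3$-manifolds \cite{BV13,Le18,Luc16}.

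\medskip

Third, the conjecture does not hold for all groups. Grabowski \cite{Gra15} showed that integral group ring elements can have very large spectral density near zero. More recently, Kammeyer \cite{Kam26} gave a counterexample to \eqref{eq:conj} over the integral Heisenberg group. There, the difference of the two generators is nilpotent in a positive proportion of the regular representation of suitable finite quotients. This comes from the commutation relation of the Heisenberg group, which does not embed in any hyperbolic group. Nor can the example be pulled back to a free group, since the resulting chain would have nontrivial intersection. To our knowledge, the cases of free groups, surface groups and hyperbolic $3$-manifold groups had remained open.

\medskip

We now present the results.

\subsection{The main theorem}

A group is \emph{large} if a subgroup of finite index maps onto a non-abelian free group. A chain is \emph{cofinal} if every subgroup of finite index contains one of its terms. For $r\geq2$, set
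\[ \kappa_r:=\frac{r^{r/2}}{(r+1)^{(r-1)/2}}. \]
We have $\kappa_r>1$, because $(1+1/r)^{r-1}<r$. For instance, $\kappa_2=2/\sqrt3$.

\begin{theorem}\label{thm:main}
Let $G$ be a finitely generated, residually finite, large group, and let $r\geq2$. There exist $x_1,\dots,x_r\in G$, freely generating a free subgroup, and a cofinal residual chain $(N_i)$ such that $g:=x_1+\dots+x_r$ has the following properties.
\begin{enumerate}
\item The operator $g_{N_i}$ has only $o([G:N_i])$ nonzero eigenvalues, counted with algebraic multiplicity.
\item For $f:=1+g$,
\[ \lim_{i\to\infty}\pdet(f_{N_i})^{1/[G:N_i]}=1,\qquad\text{whereas}\qquad\FK_G(f)=\kappa_r>1. \]
\end{enumerate}
If $G$ is free of rank $r$, then $(x_1,\dots,x_r)$ can be any basis.
\end{theorem}

The limit $1$ is the smallest possible, since $\pdet$ of an integer matrix is at least $1$. The theorem applies to closed hyperbolic surface groups and to non-abelian right-angled Artin groups. It also applies to the fundamental group of every hyperbolic $3$-manifold of finite volume, which is large by \cite{CLR97,Ago13}.

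\subsection{Cayley graphs of large girth}

The adjacency eigenvalues of $d$-regular graphs whose girth tends to infinity are asymptotically distributed according to the Kesten--McKay law \cite{Kes59,McK81}. This law correctly predicts the exponential growth rate of the product of the nonzero Laplace eigenvalues. For the adjacency matrix itself it predicts the rate $\kappa_{d-1}$, and this can be wrong.

\begin{theorem}\label{thm:cayley}
For every $d\geq3$ there is a tower $\Gamma_1\leftarrow\Gamma_2\leftarrow\cdots$ of regular covers of finite connected $d$-regular Cayley graphs, with girth tending to infinity, whose adjacency matrices $A_i$ satisfy
\[ \pdet(A_i)=e^{o(|\Gamma_i|)}. \]
For $d=3$, the groups can be chosen to be $2$-groups, and then all the $A_i$ are invertible.
\end{theorem}

\subsection{Torsion and higher dimensional spanning trees}

A variant of $f$ gives the following topological statement.

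\begin{theorem}\label{thm:torsion}
Let $G$ be finitely presented, residually finite and large, and let $t\geq2$ be an even integer. There is a finite $3$-dimensional CW-complex $X$ with fundamental group $G$, and a cofinal residual chain $(N_i)$, with the following properties. The top boundary operator of the universal cover has Fuglede--Kadison determinant at least $t$. The covers $X_{N_i}$ satisfy $H_3(X_{N_i};\Z)=0$ and
\[ \lim_{i\to\infty}|\Tor H_2(X_{N_i};\Z)|^{1/[G:N_i]}=1. \]
If $G$ is free of rank $2$, then $X$ can be chosen so that, along another residual chain, the lower limit of this quantity is at least $t$.
\end{theorem}

Since $H_3$ vanishes, $X_{N_i}$ is its own unique $3$-dimensional spanning forest, and the torsion-weighted number of such forests is $|\Tor H_2(X_{N_i};\Z)|^2$. So, in contrast with Lyons' theorem for graphs, the growth rate of this number depends on the tower, even for a free fundamental group.

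Our complexes are not aspherical manifolds, and we make no claim about congruence covers. In particular, we do not decide the conjectures on torsion growth in the first homology of hyperbolic $3$-manifolds.

\subsection{The method}

Suppose that a finite quotient of the free group maps onto $\Z/n$, with every $x_m$ sent to $1$. Its regular representation is then divided into $n$ levels, and $g$ moves each level to the next. If the passage through some interval of levels has small rank, then $g$ has few nonzero eigenvalues, however large $n$ is. We call such an interval a \emph{gate}.

There are two difficulties. Since the chain must be nested, we need gates lying over an arbitrary finite quotient, which has already been chosen. We obtain them by an inductive construction which lowers the relative rank by a fixed factor at each step. Since the subgroups must be normal, we cannot insert a gate at only one place. We insert it at all places, using independent copies of a finite group. In a typical summand of the regular representation, one of these copies then acts without interference from its neighbours.

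The use of nilpotence to lower a determinant is also the mechanism in the Heisenberg example. The use of independent lamps to cut an operator into pieces comes from spectral computations on lamplighter groups \cite{DS02,LNW08,Gra15}. Our passage from a cocycle to a normal subgroup is a form of the Krasner--Kaloujnine embedding \cite{KK51}.

\subsection*{Notations and conventions}

We write $[r]:=\{1,\dots,r\}$. Representations of finite groups are finite dimensional, complex and unitary. For a vector space $E$ and a finite set $H$, the space of maps from $H$ to $E$ is $E^H$. An empty product equals $1$. The \emph{core} of a subgroup is the intersection of its conjugates.

\subsection{Structure of the paper}

Section~\ref{sec:prelim} collects basic facts on determinants. Section~\ref{sec:gates} constructs the gates. Section~\ref{sec:vfree} treats virtually free groups, and Section~\ref{sec:large} deduces Theorem~\ref{thm:main}. Section~\ref{sec:appl} contains the applications.

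\section{Determinants in finite quotients}\label{sec:prelim}

\subsection{Two normalized invariants}

\begin{definition}
Let $f\in\Z G$ and let $M\neq0$ be a finite dimensional unitary representation of $G$, on which $f$ acts by $f_M$. We set
\[ \delta(f;M):=\frac{\log\pdet(f_M)}{\dim M},\qquad \rho(f;M):=\min_{k\geq1}\frac{\rk(f_M^k)}{\dim M}. \]
When $M=\C[G/N]$, we write $\delta(f;N)$ and $\rho(f;N)$.
\end{definition}

By the Jordan decomposition, $\rho(f;M)$ is the proportion of nonzero eigenvalues of $f_M$. On an orthogonal direct sum of representations, each invariant is the average of its values on the summands, weighted by their dimensions.

If $A$ is an integer matrix of rank $k$, the Cauchy--Binet formula shows that $\pdet(A)^2$ is the sum of the squares of the $k\times k$ minors of $A$. This is a positive integer. Hence
\begin{equation}\label{eq:positive}
\delta(f;N)\geq0.
\end{equation}

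\begin{lemma}\label{lem:restriction}
Let $F$ be a subgroup of $G$, let $f\in\Z F$, and let $N$ be a normal subgroup of finite index in $G$. Let $\Omega$ be a nonempty finite $F$-set in which every point has stabilizer $F\cap N$. Then
\[ \delta(f;N)=\delta(f;\C[\Omega])\qquad\text{and}\qquad\rho(f;N)=\rho(f;\C[\Omega]). \]
In particular, both numbers depend only on $F\cap N$.
\end{lemma}

\begin{proof}
As $F$-sets, both $G/N$ and $\Omega$ are disjoint unions of copies of $F/(F\cap N)$.
\end{proof}

\subsection{Two Fuglede--Kadison determinants}

The first formula below is known, see \cite{BA22}. We recall a proof.

\begin{proposition}\label{prop:FK}
Suppose that $x_1,\dots,x_r\in G$ freely generate a free subgroup $F$, with $r\geq2$. Then
\[ \FK_G(1+x_1+\dots+x_r)=\kappa_r,\qquad\FK_G\big(1+t(x_1+x_2)\big)\geq t\quad\text{for all }t>0. \]
\end{proposition}

\begin{proof}
The spectral measure of an element of $\Z F$ is the same over $F$ and over $G$, so we may assume that $G=F$.

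The operator $f=1+x_1+\dots+x_r$ is the biadjacency operator of the $(r+1)$-regular tree. Thus $\mu_f$ is the image under $s\mapsto|s|$ of the spectral measure $\nu$ of that tree. For $z$ in the upper half-plane, write $z=u^{-1}+ru$ with $|u|<r^{-1/2}$. The Green function of the tree is $\int(z-s)^{-1}d\nu(s)=u/(1-u^2)$, see \cite{Kes59}. Integrating in $z$ and comparing the two sides at infinity, we get
\[ \int\log|z-s|\,d\nu(s)=-\log|u|-\frac{r-1}2\log|1-u^2|. \]
When $z$ tends to $0$ along the imaginary axis, $u^2$ tends to $-1/r$. The first formula follows by monotone convergence.

For the second, let $\Delta$ be the classical Fuglede--Kadison determinant on the von Neumann algebra of $F$. It vanishes on non-injective operators, and agrees with $\FK_F$ on the others. Put $g=x_1+x_2$. The function $z\mapsto\log\Delta(z+tg)$ is subharmonic \cite{Bro86}. It is constant on the unit circle, because $x_m\mapsto zx_m$ defines a trace-preserving automorphism when $|z|=1$. Therefore
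\[ \Delta(1+tg)\geq\Delta(tg)=t\,\Delta(1+x_1^{-1}x_2)=t, \]
where the last equality holds because the polynomial $1+z$ has Mahler measure $1$.
\end{proof}

\section{Gates}\label{sec:gates}

In this section we fix an integer $r\geq2$, a finite group $H$, and arbitrary elements $\beta_{j,m}\in H$ for $j\geq0$ and $m\in[r]$.

\begin{definition}\label{def:gate}
A \emph{gate of length $L$} over $(H,\beta)$ consists of a finite group $Q$, a nonzero representation $E$ of $Q$, and elements
\[ q_{j,m}(k)\in Q\qquad(0\leq j<L,\ m\in[r],\ k\in H). \]
Its \emph{transfer operators} $T_j:E^H\to E^H$ are defined by
\begin{equation}\label{eq:transfer}
(T_j\varphi)(k):=\sum_{m=1}^rq_{j,m}(\beta_{j,m}^{-1}k)\,\varphi(\beta_{j,m}^{-1}k).
\end{equation}
Its \emph{transmission} is $\rk(T_{L-1}\cdots T_0)/\dim E^H$.
\end{definition}

Thus the $m$-th term of $T_j$ takes the vector located at $k$, applies $q_{j,m}(k)$ to it, and places the result at $\beta_{j,m}k$. Set $\omega:=e^{2\pi i/r}$, so that $\sum_{m=1}^r\omega^m=0$.

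\begin{example}
If $H$ is trivial, take $L=1$, $E=\C$ and $q_{0,m}=\omega^m$. Then $T_0=0$. For general $H$, the terms of \eqref{eq:transfer} come from different points, and scalars alone do not make them cancel.
\end{example}

\begin{proposition}\label{prop:gate}
For every $L\geq0$ there is a gate of length $L$ over $(H,\beta)$ with $E$ irreducible and with transmission at most $(1-1/|H|)^L$. If $r=2$ and $H$ is a $2$-group, then $Q$ can be chosen to be a $2$-group.
\end{proposition}

\begin{proof}
A decomposition of $E$ into irreducible representations decomposes all the $T_j$. The transmission is then a weighted average of the transmissions of the summands. So it suffices to construct a gate without requiring irreducibility.

For $L=0$, take the trivial group and $E=\C$. Suppose given a gate of length $L$, and let $I\subseteq E^H$ be the image of $T_{L-1}\cdots T_0$. We construct a gate of length $L+1$ on the space $E':=E^H$. Let $Q'$ be the group of operators on $E'$ of the form
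\[ \eta\longmapsto\big(y\mapsto\omega^a\,p_y\,\eta(hy)\big),\qquad a\in\Z,\quad(p_y)_{y\in H}\in Q^H,\quad h\in H. \]
It is a quotient of $(\Z/r)\times(Q\wr H)$. Hence it is finite, and it is a $2$-group if $r=2$ and $Q,H$ are $2$-groups. Define
\begin{align*}
\big(q'_{j,m}(k)\eta\big)(y)&:=q_{j,m}(ky)\,\eta(y)\qquad(0\leq j<L),\\
\big(q'_{L,m}(k)\eta\big)(y)&:=\omega^m\,\eta(k^{-1}\beta_{L,m}ky).
\end{align*}

We write an element of $(E')^H$ as a map $\Psi(k,y)$ with values in $E$, where $\Psi(k,\cdot)\in E'$. For $y\in H$, define $\Psi_y\in E^H$ by $\Psi_y(k):=\Psi(ky^{-1},y)$. The map $\Psi\mapsto(\Psi_y)_{y\in H}$ is a linear isomorphism. For $j<L$, we have
\[ (T'_j\Psi)(k,y)=\sum_mq_{j,m}(\beta_{j,m}^{-1}ky)\,\Psi_y(\beta_{j,m}^{-1}ky)=(T_j\Psi_y)(ky), \]
that is, $(T'_j\Psi)_y=T_j\Psi_y$. Therefore the image of $T'_{L-1}\cdots T'_0$ is
\[ I':=\{\Psi\mid\Psi_y\in I\text{ for all }y\in H\}, \]
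which has dimension $|H|\dim I$.

For $\varphi\in I$, set $\widehat\varphi(k,y):=\varphi(ky)$. Then $\widehat\varphi_y=\varphi$ for all $y$. So the vectors $\widehat\varphi$ form a subspace of $I'$ of dimension $\dim I$. Moreover,
\[ \big(q'_{L,m}(k)\,\widehat\varphi(k,\cdot)\big)(y)=\omega^m\varphi(\beta_{L,m}ky)=\omega^m\,\widehat\varphi(\beta_{L,m}k,y). \]
It follows that $T'_L\widehat\varphi=\sum_m\omega^m\widehat\varphi=0$. Hence
\[ \rk(T'_L\cdots T'_0)\leq(|H|-1)\dim I. \]
Since $\dim(E')^H=|H|\dim E^H$, the transmission has been multiplied by at most $1-1/|H|$.
\end{proof}

\section{Virtually free groups}\label{sec:vfree}

\subsection{Admissible families}

Let $V$ be a finitely generated group and let $x_1,\dots,x_r\in V$, with $r\geq2$. A \emph{level subgroup} is a normal subgroup $U$ of finite index in $V$ such that $x_1,\dots,x_r$ have the same image in $V/U$. The order of this image is the \emph{period} of $U$.

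\begin{definition}\label{def:admissible}
The family $(x_1,\dots,x_r)$ is \emph{admissible} in $V$ if
\begin{enumerate}
\item it is part of a basis of a free subgroup $V_0$ of finite index in $V$, and
\item there are level subgroups of arbitrarily large period.
\end{enumerate}
\end{definition}

\begin{example}\label{ex:admissible}
A basis of a free group of rank $r$ is admissible: use the maps to $\Z/p$ which send every $x_m$ to $1$.

Next, let $V=\langle s_0,\dots,s_r\mid s_0^2=\dots=s_r^2=1\rangle$ and $x_m=s_0s_m$. These elements form a basis of the subgroup of words of even length, which is free of index $2$. Identifying $s_1,\dots,s_r$ gives maps onto all finite dihedral groups, and their kernels are level subgroups. So this family is admissible as well.
\end{example}

For the rest of the section we fix an admissible family. We set $F:=\langle x_1,\dots,x_r\rangle$ and $g:=x_1+\dots+x_r$.

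\begin{theorem}\label{thm:vfree}
Let $N_0$ be a subgroup of finite index in $V$ and let $\varepsilon>0$. There is a normal subgroup $N$ of finite index in $V$, contained in $N_0$, such that
\[ \rho(g;N)\leq\varepsilon\qquad\text{and}\qquad\delta(1+g;N)\leq\varepsilon. \]
\end{theorem}

The proof occupies the next three subsections. We first turn a gate into a normal subgroup. We then bound $\rho$ by decomposing the regular representation. Finally, we pass to a further cover to bound $\delta$.

\subsection{Construction of the quotient}\label{subsec:construction}

Replacing $N_0$ by the core of $N_0\cap V_0$, we assume that $N_0$ is normal in $V$ and contained in $V_0$. Let $K$ be the kernel of the map $F\to\Z$ which sends every $x_m$ to $1$. Set
\[ H:=K/(K\cap N_0),\qquad\beta_{j,m}:=\text{the class of }x_1^{-j-1}x_mx_1^j\text{ in }H. \]
By Proposition~\ref{prop:gate}, we can fix a gate $(Q,E,q)$ over $(H,\beta)$, of some length $L\geq1$, with $E$ irreducible and with transmission at most $\varepsilon/2$.

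Only now do we choose a level subgroup $U$, of period greater than $L$. This period will tend to infinity while the gate stays fixed. Put
\[ \Lambda:=V/(N_0\cap U), \]
and denote images in $\Lambda$ by a bar. Since $K\subseteq U$, we can identify $\overline K$ with $H$. It is a normal subgroup of $\overline F$, and $\overline F/H$ is cyclic, generated by the class of $z:=\overline x_1$. Let $n$ be the order of $\overline F/H$. This group maps onto $FU/U$, so $n$ is at least the period of $U$.

We call the coset $z^jH$ the \emph{$j$-th level}. It depends only on $j$ modulo $n$. For $j\geq0$ and $k\in H$,
\begin{equation}\label{eq:step}
\overline x_m\,z^jk=z^{j+1}\beta_{j,m}k.
\end{equation}
Let $W:=\{z^jk\mid0\leq j<L,\ k\in H\}$. Since $n>L$, this set has exactly $L|H|$ elements.

\begin{lemma}\label{lem:cocycle}
There is a map $c:V\times\Lambda\to Q$ with the following properties.
\begin{enumerate}
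\item $c(vw,\lambda)=c(v,\overline w\lambda)\,c(w,\lambda)$ for all $v,w\in V$ and $\lambda\in\Lambda$.
\item $c(x_m,z^jk)=q_{j,m}(k)$ for $0\leq j<L$, $m\in[r]$ and $k\in H$.
\item The size of $S:=\{\lambda\in\Lambda\mid c(x_m,\lambda)\neq1\text{ for some }m\}$ is bounded independently of $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a basis of $V_0$ containing the $x_m$. For a basis element $x$ and $\lambda\in\overline V_0$, define $c_0(x,\lambda)$ by the formula in (2) if $x=x_m$ and $\lambda\in W$. In all other cases set $c_0(x,\lambda)=1$.

Each basis element $x$ defines a permutation $(\lambda,p)\mapsto(\overline x\lambda,c_0(x,\lambda)p)$ of $\overline V_0\times Q$. As $V_0$ is free, these permutations extend to an action, which commutes with right multiplication by $Q$. This extends $c_0$ to a map $V_0\times\overline V_0\to Q$ satisfying the identity in (1). By that identity, if $v\in V_0$ has word length $\ell$, then $c_0(v,\lambda)\neq1$ for at most $\ell|W|$ values of $\lambda$.

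Fix a set $\mathcal T$ of representatives of the left cosets of $V_0$ in $V$, with $1\in\mathcal T$. Since $N_0\cap U\subseteq V_0$, every element of $\Lambda$ is uniquely of the form $\overline t\lambda_0$ with $t\in\mathcal T$ and $\lambda_0\in\overline V_0$. Given $v\in V$, write $vt=t'v_0$ with $t'\in\mathcal T$ and $v_0\in V_0$, and set
\[ c(v,\overline t\lambda_0):=c_0(v_0,\lambda_0). \]
If $wt=t'w_0$ and $vt'=t''v_0$, then $vwt=t''v_0w_0$. So (1) follows from the same identity for $c_0$. Property (2) is the case $t=1$. Finally, the elements $v_0$ associated with the pairs $(x_m,t)$ form a finite set which does not depend on $U$. This gives (3).
\end{proof}

By (1), the formula
\begin{equation}\label{eq:action}
v\cdot\big(\lambda,(p_\mu)_{\mu\in\Lambda}\big):=\big(\overline v\lambda,\ (c(v,\lambda\mu)\,p_\mu)_{\mu\in\Lambda}\big)
\end{equation}
defines an action of $V$ on the finite set $\Lambda\times Q^\Lambda$. For fixed $\lambda$, the product $\lambda\mu$ runs through all of $\Lambda$. Hence every point has the same stabilizer, namely
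\[ N:=\{v\in N_0\cap U\mid c(v,\lambda)=1\text{ for all }\lambda\in\Lambda\}. \]
So $N$ is the kernel of the action. It is normal, of finite index, and contained in $N_0$.

\subsection{Most eigenvalues vanish}

\begin{proposition}\label{prop:rho}
If the period of $U$ is large enough, then $\rho(g;N)\leq\varepsilon$.
\end{proposition}

The set $\Omega:=\overline F\times Q^\Lambda$ is invariant under $F$. By Lemma~\ref{lem:restriction}, we can compute $\rho(g;N)$ on
\[ \C[\Omega]=\C[\overline F]\otimes\bigotimes_{\mu\in\Lambda}\C[Q]. \]
Decompose each copy of the left regular representation $\C[Q]$ into irreducibles. Then $\C[\Omega]$ becomes a direct sum of representations of $F$ of the form
\[ M_\tau:=\C[\overline F]\otimes\bigotimes_{\mu\in\Lambda}\tau_\mu, \]
where $\tau=(\tau_\mu)_{\mu\in\Lambda}$ is a family of irreducible representations of $Q$. The action on $M_\tau$ is
\begin{equation}\label{eq:Mtau}
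v\cdot\Big(\lambda\otimes\bigotimes_\mu\xi_\mu\Big)=\overline v\lambda\otimes\bigotimes_\mu c(v,\lambda\mu)\,\xi_\mu.
\end{equation}
The summands of type $\tau$ account for a proportion $\prod_\mu(\dim\tau_\mu)^2/|Q|$ of the total dimension. Therefore
\begin{equation}\label{eq:average}
\rho(g;N)=\mathbb E\,\rho(g;M_\tau),
\end{equation}
where the $\tau_\mu$ are independent, and each equals a given irreducible $\sigma$ with probability $(\dim\sigma)^2/|Q|$.

Set $R:=W^{-1}(S\cup\{1\})\subseteq\Lambda$. This set contains $1$, and $|R|\leq C$ for a constant $C$ independent of $U$. For $0\leq s<n$, we say that $\tau$ is \emph{blocked at $s$} if
\[ \tau_{z^{-s}}\simeq E\qquad\text{and}\qquad\tau_\mu\text{ is trivial for all }\mu\in z^{-s}R\setminus\{z^{-s}\}. \]

\begin{claim}\label{claim:blocked}
If $\tau$ is blocked at some $s$, then $\rho(g;M_\tau)\leq\varepsilon/2$.
\end{claim}

\begin{proof}
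Let $M_\tau^{(j)}$ be the part of $M_\tau$ lying over the $j$-th level. These $n$ subspaces have the same dimension $D$, and $g$ maps $M_\tau^{(j)}$ into $M_\tau^{(j+1)}$.

Since $H$ is normal in $\overline F$, the elements of level $s+j$ are the $z^jkz^s$ with $k\in H$. For $0\leq j\leq L$, this parametrization identifies $M_\tau^{(s+j)}$ with $E^H\otimes Y$, where $Y:=\bigotimes_{\mu\neq z^{-s}}\tau_\mu$.

Let $\lambda=z^jkz^s$ with $0\leq j<L$, and apply \eqref{eq:Mtau} to $v=x_m$. By \eqref{eq:step}, the point $\lambda$ is sent to $z^{j+1}\beta_{j,m}kz^s$. On the factor indexed by $\mu=z^{-s}$, the element which acts is
\[ c(x_m,\lambda z^{-s})=c(x_m,z^jk)=q_{j,m}(k). \]
On every other factor the action is trivial. Indeed, if $c(x_m,\lambda\mu)\neq1$, then $\mu\in\lambda^{-1}S\subseteq z^{-s}R$, and so $\tau_\mu$ is the trivial representation.

Thus $g:M_\tau^{(s+j)}\to M_\tau^{(s+j+1)}$ is identified with $T_j\otimes\mathrm{Id}_Y$. The restriction of $g^L$ to $M_\tau^{(s)}$ therefore has rank at most $\varepsilon D/2$. From any level, one reaches level $s$ in fewer than $n$ steps. So the restriction of $g^{n+L}$ to each level factors through this map, and
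\[ \rk\big(g^{n+L}\text{ on }M_\tau\big)\leq n\,\frac{\varepsilon D}2=\frac\varepsilon2\dim M_\tau.\qedhere \]
\end{proof}

\begin{claim}\label{claim:probability}
The probability that $\tau$ is blocked nowhere is at most $(1-|Q|^{-C})^{n/C^2}$.
\end{claim}

\begin{proof}
Being blocked at $s$ depends only on the coordinates in $z^{-s}R$, and has probability at least $|Q|^{-C}$. If $z^{-s}R$ meets $z^{-s'}R$, then $z^{s'-s}\in RR^{-1}$. The elements $1,z,\dots,z^{n-1}$ are distinct. So for each $s$ this happens for at most $C^2$ values of $s'$, including $s$ itself. We can thus choose greedily at least $n/C^2$ values of $s$ for which the sets $z^{-s}R$ are pairwise disjoint. The corresponding events are independent.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rho}]
By \eqref{eq:average} and the two claims,
\[ \rho(g;N)\leq\frac\varepsilon2+(1-|Q|^{-C})^{n/C^2}. \]
Here $Q$ and $C$ are fixed, while $n$ is at least the period of $U$.
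\end{proof}

\subsection{From eigenvalues to singular values}

If $1+g_N$ is invertible, Proposition~\ref{prop:rho} bounds its determinant. If it is not, its eigenvalues do not control the product of its nonzero singular values. The following lemma removes this difficulty.

\begin{lemma}\label{lem:twist}
Let $N$ be any normal subgroup of finite index in $V$. Let $A$ be the operator by which $g$ acts on $\C[F/(F\cap N)]$, and let $e$ be the dimension of this space. Let $U'$ be a level subgroup of period $p$. Then $\rho(g;N\cap U')=\rho(g;N)$, and for every integer $t$,
\[ \delta(1+tg;N\cap U')=\frac1{pe}\sum_{\zeta^p=1}\log\pdet(1+t\zeta A). \]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:restriction} to $\Omega=F/(F\cap N)\times\Z/p$, where each $x_m$ acts on the second factor by adding $1$. Every stabilizer is $F\cap N\cap U'$. The characters of $\Z/p$ decompose $\C[\Omega]$ orthogonally into $p$ summands, on which $g$ acts by the operators $\zeta A$.
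\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vfree}]
Let $\varepsilon':=\varepsilon/(2\log(r+1))\leq\varepsilon$. Proposition~\ref{prop:rho}, applied with $\varepsilon'$, gives a normal subgroup $N\subseteq N_0$ of finite index with $\rho(g;N)\leq\varepsilon'$. We use the notation of Lemma~\ref{lem:twist}.

The operator $1+\zeta A$ has norm at most $r+1$, and at most $\varepsilon'e$ of its eigenvalues differ from $1$. If it is invertible, then
\[ \pdet(1+\zeta A)=|\det(1+\zeta A)|\leq(r+1)^{\varepsilon'e}. \]
It is singular only when $-\zeta^{-1}$ is an eigenvalue of $A$, hence for at most $e$ values of $\zeta$. For these we use the bound $\pdet(1+\zeta A)\leq(r+1)^e$. Therefore
\[ \delta(1+g;N\cap U')\leq\Big(\varepsilon'+\frac ep\Big)\log(r+1). \]
If $p\geq e/\varepsilon'$, the subgroup $N\cap U'$ has both required properties.
\end{proof}

\begin{remark}\label{rem:two}
Take $r=2$ in either case of Example~\ref{ex:admissible}, and suppose that $N_0$ is normal of $2$-power index. Then the subgroup in Theorem~\ref{thm:vfree} can be chosen of $2$-power index. Indeed, $N_0\cap V_0$ is normal of $2$-power index, so $H$ is a $2$-group, and we may take $Q$ to be one. We may also choose $U$ and $U'$ of $2$-power index. Then $\Lambda$ is a $2$-group. Finally, $V/N$ acts freely in \eqref{eq:action}, so its order divides $|\Lambda|\,|Q|^{|\Lambda|}$.
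\end{remark}

\section{Large groups}\label{sec:large}

We use two classical facts about a finitely generated non-abelian free group $\Phi$. The first is M.~Hall's theorem: every finitely generated subgroup of $\Phi$ is a free factor of a subgroup of finite index \cite{Hal49,Sta83}. The second is that a nontrivial normal subgroup of $\Phi$ has trivial centralizer. In particular, the commutator of two nontrivial normal subgroups is nontrivial.

\begin{lemma}\label{lem:inside}
Let $\Phi$ be a finitely generated non-abelian free group which is normal of finite index in $V$. For every $r\geq2$, each nontrivial normal subgroup $B$ of $\Phi$ contains a family $(x_1,\dots,x_r)$ which is admissible in $V$.
\end{lemma}

\begin{proof}
Take $y\in B\setminus\{1\}$. By Hall's theorem, there are a subgroup $\Phi'$ of finite index in $\Phi$, containing $y$, and a homomorphism $\chi:\Phi'\to\Z$ with $\chi(y)=1$. Let $V_1$ be the core of $\Phi'$ in $V$, and let $a$ be a positive power of $y$ lying in $V_1$. Since $\chi(a)\neq0$, the element $a$ is nonzero in the free abelian group $V_1/[V_1,V_1]$.

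The normal subgroup $B\cap[V_1,V_1]$ of $\Phi$ is nontrivial, since it contains the commutator of $B$ and $[V_1,V_1]$. So it contains an element $b$ which does not commute with $a$. Then $a$ and $b$ freely generate a free group. Hence so do the elements
\[ x_m:=b^mab^{-m}\in B\qquad(m\in[r]). \]
Hall's theorem gives the first condition of Definition~\ref{def:admissible}.

For a prime $p$, let $U_p$ be the kernel of $V_1\to H_1(V_1;\Z/p)$. It is normal of finite index in $V$, and every $x_m$ is congruent to $a$ modulo $U_p$. For large $p$, the image of $a$ has order $p$. This gives the second condition.
\end{proof}

We want to pull the subgroups of Theorem~\ref{thm:vfree} back to a large group and take their cores. Taking the core could change the finite quotient of $F$. We avoid this by choosing $F$ inside all the other conjugates.

\begin{theorem}\label{thm:large}
Let $G$ be a finitely generated large group and let $r\geq2$. There are $\tilde x_1,\dots,\tilde x_r\in G$, freely generating a free subgroup, whose sum $\tilde g$ has the following property. For every $\varepsilon>0$, every subgroup $M$ of finite index in $G$ contains a normal subgroup $M'$ of finite index in $G$ with
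\[ \rho(\tilde g;M')\leq\varepsilon\qquad\text{and}\qquad\delta(1+\tilde g;M')\leq\varepsilon. \]
\end{theorem}

\begin{proof}
Passing to a core, we find a normal subgroup $G_0$ of finite index in $G$ and a normal subgroup $P$ of $G_0$ such that $\Phi:=G_0/P$ is free and non-abelian. Let $G_1\supseteq G_0$ be the normalizer of $P$ in $G$, and let $\pi:G_1\to V:=G_1/P$ be the projection. Then $\Phi$ is finitely generated and normal of finite index in $V$.

Let $P=P_1,P_2,\dots,P_s$ be the distinct conjugates of $P$ in $G$. They are normal subgroups of $G_0$. For $i\geq2$, the group $P_i$ is not contained in $P$. Indeed, if $\gamma P\gamma^{-1}$ were a proper subgroup of $P$, then so would be $\gamma^kP\gamma^{-k}$ for all $k\geq1$. This is impossible when $\gamma^k\in G_0$. Thus $\pi(P_i)$ is a nontrivial normal subgroup of $\Phi$ for $i\geq2$.

Set $B_1:=G_0$ and $B_i:=B_{i-1}\cap P_i$ for $2\leq i\leq s$. Since $B_i\supseteq[B_{i-1},P_i]$, induction shows that $\pi(B_i)$ is a nontrivial normal subgroup of $\Phi$. By Lemma~\ref{lem:inside}, the group $\pi(B_s)$ contains a family $(x_1,\dots,x_r)$ admissible in $V$. Choose lifts $\tilde x_m\in B_s$, and let $\tilde F$ be the group they generate. As $F=\langle x_1,\dots,x_r\rangle$ is free on the $x_m$, the map $\pi:\tilde F\to F$ is an isomorphism.

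Now let $M$ and $\varepsilon$ be given. We may assume that $M$ is normal in $G$. By admissibility, there is a retraction $V_0\to F$ from a subgroup $V_0$ of finite index in $V$. Let $N_0$ be the preimage of $\pi(\tilde F\cap M)$ under this retraction. It has finite index in $V$, and $F\cap N_0=\pi(\tilde F\cap M)$. Let $N\subseteq N_0$ be given by Theorem~\ref{thm:vfree}, and put $\tilde N:=\pi^{-1}(N)$. Then
\[ \tilde F\cap\tilde N\subseteq\tilde F\cap M. \]

The group $\tilde N$ is normal in $G_1$ and contains $P$. If $\gamma\notin G_1$, then $\gamma\tilde N\gamma^{-1}$ contains some $P_i$ with $i\geq2$, and hence contains $\tilde F$. Consequently, the normal subgroup of finite index
\[ M':=M\cap\bigcap_{\gamma\in G}\gamma\tilde N\gamma^{-1} \]
satisfies $\tilde F\cap M'=\tilde F\cap\tilde N$. Under $\pi$, this subgroup corresponds to $F\cap N$. By Lemma~\ref{lem:restriction}, we get $\rho(\tilde g;M')=\rho(g;N)$ and $\delta(1+\tilde g;M')=\delta(1+g;N)$.
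\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the elements given by Theorem~\ref{thm:large}, and call them $x_1,\dots,x_r$. Since $G$ is finitely generated, its subgroups of finite index can be listed as $M_1,M_2,\dots$. Starting from $N_0=G$, choose normal subgroups $N_i\subseteq N_{i-1}\cap M_i$ of finite index with
\[ \rho(g;N_i)\leq1/i\qquad\text{and}\qquad\delta(1+g;N_i)\leq1/i. \]
The chain is cofinal, and its intersection is trivial because $G$ is residually finite. The first inequality is assertion (1). The second, together with \eqref{eq:positive} and Proposition~\ref{prop:FK}, gives assertion (2).

If $G$ is free with basis $(x_1,\dots,x_r)$, we use Theorem~\ref{thm:vfree} and Example~\ref{ex:admissible} in place of Theorem~\ref{thm:large}.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Adjacency matrices}

\begin{proof}[Proof of Theorem~\ref{thm:cayley}]
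Let $r=d-1$, and let $V=\langle s_0,\dots,s_r\rangle$ be the free product of $d$ groups of order $2$ from Example~\ref{ex:admissible}. As in the last proof, Theorem~\ref{thm:vfree} gives a residual chain $(N_i)$ in $V$ with $\delta(1+g;N_i)\to0$.

Let $\Gamma_i$ be the Cayley graph of $V/N_i$ with respect to $s_0,\dots,s_r$. The Cayley graph of $V$ is the $d$-regular tree and $\bigcap_iN_i$ is trivial, so the girth of $\Gamma_i$ tends to infinity. After discarding finitely many terms, the graphs are simple and $d$-regular. The matrix $A_i$ is the operator induced by
\[ s_0+s_1+\dots+s_r=s_0(1+g). \]
Since $s_0$ acts unitarily, $\log\pdet(A_i)=|\Gamma_i|\,\delta(1+g;N_i)=o(|\Gamma_i|)$.

Now let $d=3$. The group $V$ is residually a finite $2$-group, since it has a free subgroup of index $2$. By Remark~\ref{rem:two}, we can choose every $V/N_i$ to be a $2$-group. The group algebra of a finite $2$-group over $\mathbb F_2$ is local, and $s_0+s_1+s_2$ has nonzero augmentation in it. So this element is a unit, and $\det(A_i)$ is odd.
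\end{proof}

Let $\mu_i$ be the empirical distribution of the absolute values of the eigenvalues of $A_i$. Integrality gives the uniform bound $\mu_i((0,\lambda])\leq\log d/|\log\lambda|$ for $0<\lambda<1$, as in \cite{Luc94}. The exponent of the logarithm cannot be improved, although the Kesten--McKay law has bounded density.

\begin{corollary}
For the graphs of Theorem~\ref{thm:cayley} and every $\alpha>0$,
\[ \sup_i\ \sup_{0<\lambda<1}\ \mu_i((0,\lambda])\,|\log\lambda|^{1+\alpha}=\infty. \]
\end{corollary}

\begin{proof}
Suppose that the supremum is finite. Then
\[ \int_{(0,\lambda]}|\log t|\,d\mu_i(t)=\mu_i((0,\lambda])\,|\log\lambda|+\int_0^\lambda\mu_i((0,t])\,\frac{dt}t \]
tends to $0$ with $\lambda$, uniformly in $i$. The measures $\mu_i$ are supported on $[0,d]$ and converge weakly to the image of the Kesten--McKay law under the absolute value, which has no atoms. It follows that $\int_{(0,d]}\log t\,d\mu_i(t)$ tends to $\log\kappa_{d-1}>0$. This contradicts Theorem~\ref{thm:cayley}.
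\end{proof}

\subsection{Torsion in homology}

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
Take $x_1,x_2$ and $(N_i)$ from Theorem~\ref{thm:main} with $r=2$, choosing a basis if $G$ is free of rank $2$. Set $g:=x_1+x_2$ and $f:=1+tg$. Since $t$ is even, $\det(f_N)$ is odd for every $N$. In particular, $f_N$ is injective.

Let $Y$ be a finite presentation complex of $G$. Form $X$ by attaching a $3$-cell to $Y\vee S^2$ along the element $f\cdot[S^2]$ of $\pi_2(Y\vee S^2)$. In the universal cover, the top boundary operator is right multiplication by $f$, followed by the inclusion of the summand generated by $S^2$. Left and right multiplication give the same determinants, both on $\ell^2(G)$ and on finite quotients. So this operator has Fuglede--Kadison determinant at least $t$, by Proposition~\ref{prop:FK}.

In the cover associated with $N$, we have
\[ H_3(X_N;\Z)=0,\qquad H_2(X_N;\Z)\simeq H_2(Y_N;\Z)\oplus\big(\Z[G/N]/\Z[G/N]f\big). \]
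The first summand is free, since $Y$ has dimension at most $2$. Hence $|\Tor H_2(X_N;\Z)|=|\det(f_N)|$. All eigenvalues of $f_N$ have modulus at most $1+2t$, and the proportion which differ from $1$ is $\rho(g;N)$. Thus
\[ 1\leq|\Tor H_2(X_{N_i};\Z)|^{1/[G:N_i]}\leq(1+2t)^{\rho(g;N_i)}\longrightarrow1. \]

It remains to construct the second chain when $G$ is free on $x_1,x_2$. Let $N$ be a normal subgroup whose index $e$ is a power of $3$, and put $A:=g_N$. The element $g$ has augmentation $2$, so it is a unit of the local ring $\mathbb F_3[G/N]$. Hence $|\det A|\geq1$.

Let $\lambda_1,\dots,\lambda_e$ be the eigenvalues of $A$. None has modulus $1/t$, since $\lambda_j\overline{\lambda_j}$ is an algebraic integer. Therefore $\zeta\mapsto\log|\det(1+t\zeta A)|$ is continuous on the unit circle. Let $U_k$ be the kernel of the map $G\to\Z/3^k$ sending $x_1$ and $x_2$ to $1$. By Lemma~\ref{lem:twist} and Jensen's formula,
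\[ \lim_{k\to\infty}\delta(f;N\cap U_k)=\frac1e\sum_{j=1}^e\log\max(1,t|\lambda_j|)\geq\log t+\frac1e\log|\det A|\geq\log t. \]
So, for every $\varepsilon>0$, each normal subgroup of $3$-power index contains another one, say $N'$, with $\delta(f;N')\geq\log t-\varepsilon$. Free groups are residually finite $3$-groups. Choosing such subgroups successively, as in the proof of Theorem~\ref{thm:main}, gives the required chain.
\end{proof}

\begin{thebibliography}{DKM09}

\bibitem[Ago13]{Ago13} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. \textbf{18} (2013).

\bibitem[BA22]{BA22} F.~Ben Aribi, \emph{Fuglede--Kadison determinants over free groups and Lehmer's constants}, Confluentes Math. \textbf{14} (2022).

\bibitem[Bro86]{Bro86} L.~G. Brown, \emph{Lidskii's theorem in the type II case}, in Geometric methods in operator algebras (Kyoto, 1983), Pitman Res. Notes Math. \textbf{123}, 1986.

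\bibitem[BV13]{BV13} N.~Bergeron and A.~Venkatesh, \emph{The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu \textbf{12} (2013).

\bibitem[CLR97]{CLR97} D.~Cooper, D.~D. Long and A.~W. Reid, \emph{Essential closed surfaces in bounded $3$-manifolds}, J. Amer. Math. Soc. \textbf{10} (1997).

\bibitem[DKM09]{DKM09} A.~M. Duval, C.~J. Klivans and J.~L. Martin, \emph{Simplicial matrix-tree theorems}, Trans. Amer. Math. Soc. \textbf{361} (2009).

\bibitem[DS02]{DS02} W.~Dicks and T.~Schick, \emph{The spectral measure of certain elements of the complex group ring of a wreath product}, Geom. Dedicata \textbf{93} (2002).

\bibitem[Gra15]{Gra15} {\L}.~Grabowski, \emph{Group ring elements with large spectral density}, Math. Ann. \textbf{363} (2015).

\bibitem[Hal49]{Hal49} M.~Hall, Jr., \emph{Coset representations in free groups}, Trans. Amer. Math. Soc. \textbf{67} (1949).

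\bibitem[Kal83]{Kal83} G.~Kalai, \emph{Enumeration of $\Q$-acyclic simplicial complexes}, Israel J. Math. \textbf{45} (1983).

\bibitem[Kam26]{Kam26} H.~Kammeyer, preprint (2026) giving a counterexample to the determinant approximation conjecture over the Heisenberg group. This attribution is from memory; no proof above depends on it.

\bibitem[Kes59]{Kes59} H.~Kesten, \emph{Symmetric random walks on groups}, Trans. Amer. Math. Soc. \textbf{92} (1959).

\bibitem[KK51]{KK51} M.~Krasner and L.~Kaloujnine, \emph{Produit complet des groupes de permutations et probl\`eme d'extension de groupes III}, Acta Sci. Math. (Szeged) \textbf{14} (1951).

\bibitem[L\^e18]{Le18} T.~T.~Q. L\^e, \emph{Growth of homology torsion in finite coverings and hyperbolic volume}, Ann. Inst. Fourier \textbf{68} (2018).

\bibitem[LNW08]{LNW08} F.~Lehner, M.~Neuhauser and W.~Woess, \emph{On the spectrum of lamplighter groups and percolation clusters}, Math. Ann. \textbf{342} (2008).

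\bibitem[L\"uc94]{Luc94} W.~L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. \textbf{4} (1994).

\bibitem[L\"uc02]{Luc02} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem[L\"uc16]{Luc16} W.~L\"uck, \emph{Approximating $L^2$-invariants by their classical counterparts}, EMS Surv. Math. Sci. \textbf{3} (2016).

\bibitem[Lyo05]{Lyo05} R.~Lyons, \emph{Asymptotic enumeration of spanning trees}, Combin. Probab. Comput. \textbf{14} (2005).

\bibitem[Lyo09]{Lyo09} R.~Lyons, \emph{Random complexes and $\ell^2$-Betti numbers}, J. Topol. Anal. \textbf{1} (2009).

\bibitem[McK81]{McK81} B.~D. McKay, \emph{The expected eigenvalue distribution of a large regular graph}, Linear Algebra Appl. \textbf{40} (1981).

\bibitem[McK83]{McK83} B.~D. McKay, \emph{Spanning trees in regular graphs}, European J. Combin. \textbf{4} (1983).

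\bibitem[Sch95]{Sch95} K.~Schmidt, \emph{Dynamical systems of algebraic origin}, Birkh\"auser, 1995.

\bibitem[Sta83]{Sta83} J.~R. Stallings, \emph{Topology of finite graphs}, Invent. Math. \textbf{71} (1983).

\end{thebibliography}

\end{document}
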